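# Hyperbolic groups of small rational and large integral cohomological dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Davis asked whether a torsion-free hyperbolic group $G$ can satisfy $\operatorname{cd}_{\mathbb Q}G/\operatorname{cd}_{\mathbb Z}G<2/3$. We show that this ratio can be arbitrarily small. For every $r\ge1$ we construct a torsion-free hyperbolic group with $\operatorname{cd}_{\mathbb Q}=(5^r-1)/2$ and $\operatorname{cd}_{\mathbb Z}=3(6^r-1)/5$. We also obtain pairs of $n$-dimensional hyperbolic groups whose direct product has dimension $n+o(n)$.

## 1. Introduction

Write $\operatorname{cd}_R G$ for the cohomological dimension of a group $G$ over a ring $R$. One always has $\operatorname{cd}_{\mathbb Q}G\le \operatorname{cd}_{\mathbb Z}G$. We study how far apart these numbers can be when $G$ has a finite classifying space.

### Previous results

Bestvina and Mess [BM] constructed torsion-free hyperbolic groups with $\operatorname{cd}_{\mathbb Q}=2$ and $\operatorname{cd}_{\mathbb Z}=3$. Further examples, of finite index in Coxeter groups, are due to Bestvina [Be], Dicks–Leary [DL] and Dranishnikov [D1, D2]. Direct powers make the difference between the two dimensions large, but they are not hyperbolic and leave the ratio at $2/3$. Dranishnikov [D3] constructed Markov compacta of rational dimension one and arbitrarily large covering dimension, but that construction does not produce groups.

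The following question of Davis is recorded in Kapovich's problem list from the 2005 AIM workshop on boundaries [K].

> **Question.** Is there a torsion-free hyperbolic group $G$ with $\operatorname{cd}_{\mathbb Q}G/\operatorname{cd}_{\mathbb Z}G<2/3$?

To my knowledge, no group with a finite classifying space, hyperbolic or not, was known to have ratio below $2/3$.

### New results

The answer is yes, and the infimum of the ratio is $0$.

**Theorem A.** *For every $r\ge 1$ there is a torsion-free hyperbolic group $G_r$ with*
$$\operatorname{cd}_{\mathbb Q}G_r=\frac{5^r-1}{2},\qquad \operatorname{cd}_{\mathbb Z}G_r=\operatorname{cd}_{\mathbb F_2}G_r=\frac{3(6^r-1)}{5}.$$

The first three pairs of dimensions are $(2,3)$, $(12,21)$ and $(62,129)$. In particular, no linear function of $\operatorname{cd}_{\mathbb Q}$ bounds $\operatorname{cd}_{\mathbb Z}$.

Within a superlinear range, the dimensions at different primes can be prescribed independently.

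**Theorem B.** *For each prime $p$ there are constants $\alpha_p>1$ and $c_p>0$ with the following property. Let $d\ge2$, let $S$ be a finite set of primes, and for $p\in S$ let $n_p$ be an integer with $d\le n_p\le c_p\,d^{\alpha_p}$. Then there is a torsion-free hyperbolic group $G$ such that*

- *$\operatorname{cd}_{\mathbb F_p}G=n_p$ for all $p\in S$;*
- *$\operatorname{cd}_kG=d$ for every field $k$ whose characteristic is not in $S$.*

The first consequence concerns boundaries. The second strengthens Dranishnikov's theorem [D1] that dimension need not be additive under direct products.

**Corollary C.**

1. *There are hyperbolic groups with $\dim_{\mathbb Q}\partial G/\dim\partial G$ arbitrarily small.*
2. *There is $\beta<1$ such that, for all large $n$, there are torsion-free hyperbolic groups $G,H$ with*
$$\operatorname{cd}_{\mathbb Z}G=\operatorname{cd}_{\mathbb Z}H=n,\qquad \operatorname{cd}_{\mathbb Z}(G\times H)\le n+O(n^\beta).$$

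The leading term in (2) is optimal, since $G\times H$ contains $G$.

### Method

Our dimension computation resembles the method by which Nucinkis and Petrosyan [NP] compute the virtually cyclic dimension of mapping class groups. They assemble a classifying space from the push-outs of Lück and Weiermann [LW], so that its dimension is bounded in terms of the individual attached pieces. They then prove the bound sharp by a diagonal argument. When two pieces are attached along the same space, the restriction map in the Mayer–Vietoris sequence is a diagonal, and so is not onto.

Our argument has two similar halves and works over an arbitrary field. Our pieces are cones on the links of a finite simplicial complex $L$. To keep the space aspherical, different cones share only parts of their bases, and the diagonal becomes a sum of partial diagonals. The outcome is expressed by the Leray number $\lambda_k(L)$, defined in Section 2.

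**Theorem D.** *For every finite simplicial complex $L$ there is a torsion-free hyperbolic group $G_L$ such that $\operatorname{cd}_kG_L=\lambda_k(L)$ for every field $k$.*

Dimension formulas of this kind are known for Coxeter groups [Be, D1, CKV] and for thin complexes of groups [PP]. What matters here is that $L$ need not be flag. The negative curvature comes from the work of Januszkiewicz and Świątkowski [JS1], and our space is a variant of their developments of billiards [JS2].

Allowing non-flag complexes lets us use Ayzenberg's composition of simplicial complexes [Ay]. Composing with the six-vertex projective plane multiplies the Leray number by roughly $6$ in characteristic $2$, but only by roughly $5$ in other characteristics. The idea of amplifying a constant gap by iterated composition is borrowed from Boolean function complexity; see [NW], including Kushilevitz's six-variable example described there.

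## 2. Leray numbers

Simplicial complexes contain the empty face, and $\widetilde H_{-1}(\{\varnothing\};k)=k$. For a finite complex $L$ with vertex set $V$ and a set $T$, let $L[T]$ be the induced subcomplex, consisting of the faces contained in $T$. For a field $k$, put
$$h_k(L)=\max\{j:\widetilde H_{j-1}(L;k)\neq0\},\qquad \lambda_k(L)=\max_{T\subseteq V}h_k(L[T]).$$
Here $h_k(L)=-\infty$ if $L$ is $k$-acyclic. Thus the *Leray number* $\lambda_k(L)$ is the least $n$ such that all induced subcomplexes have zero reduced homology in degrees $\ge n$.

Clearly $\lambda_k(L[T])\le\lambda_k(L)$. A simplex has Leray number $0$. Any other complex has Leray number at least $1$, because a minimal non-face induces a sphere.

For a vertex $v$ and $T\subseteq V\smallsetminus\{v\}$, the pair $(L[T\cup v],L[T])$ gives an exact sequence
$$\widetilde H_j(L[T])\to\widetilde H_j(L[T\cup v])\to\widetilde H_{j-1}((\operatorname{lk}v)[T])\to\widetilde H_{j-1}(L[T]).\tag{1}$$
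The next lemma is standard.

**Lemma 2.1.** *For every face $\sigma$ of $L$, we have $\lambda_k(\operatorname{lk}\sigma)\le\lambda_k(L)$.*

*Proof.* If $j>\lambda_k(L)$, the second and fourth terms of (1) vanish, and hence so does the third. This proves the claim for a vertex. The link of any face is an iterated vertex link. ∎

**Lemma 2.2.** *Let $F$ be a field and let $1\le n\le\lambda_F(L)$. There is a finite complex $M$ with $\lambda_F(M)=n$ and $\lambda_k(M)\le\lambda_k(L)$ for every field $k$.*

*Proof.* Consider the complexes obtained from $L$ by repeatedly taking links and induced subcomplexes. They all satisfy the required inequalities, by Lemma 2.1. Among those with $\lambda_F\ge n$, choose $M$ with the fewest vertices, and put $j=\lambda_F(M)$.

Every proper induced subcomplex of $M$ has Leray number less than $n$ over $F$, so it has no reduced homology in degree $j-1$. Hence $\widetilde H_{j-1}(M;F)\ne0$. By (1), this group injects into $\widetilde H_{j-2}(\operatorname{lk}_Mv;F)$ for any vertex $v$. Minimality now gives
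$$j-1\le\lambda_F(\operatorname{lk}_Mv)<n,$$
so $j=n$. ∎

## 3. Amplifying the dependence on the field

Let $K$ be a complex with vertex set $[m]=\{1,\dots,m\}$. Let $L_1,\dots,L_m$ be finite complexes with disjoint nonempty vertex sets $V_1,\dots,V_m$. Their *composition* [Ay] is
$$K(L_1,\dots,L_m)=\Big\{\sigma\subseteq\bigsqcup_i V_i\ :\ \{i:\sigma\cap V_i\notin L_i\}\in K\Big\}.$$
When all the $L_i$ are copies of $L$, we write $K\circ L$.

Ayzenberg shows that the composition is homotopy equivalent to the join $K*L_1*\dots*L_m$. We include a proof of the consequence that we need.

**Lemma 3.1.** $h_k\big(K(L_1,\dots,L_m)\big)=h_k(K)+\sum_i h_k(L_i)$.

*Proof.* Let $C(\cdot)$ be the augmented chain complex over $k$, graded so that a face with $j$ vertices has degree $j$. It takes joins to tensor products, so $h_k$ is additive under joins.

Given complexes $B_i\supseteq L_i$ on disjoint vertex sets, put
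$$J(B_1,\dots,B_m)=\big\{\sigma_1\cup\dots\cup\sigma_m:\ \sigma_i\in B_i,\ \{i:\sigma_i\notin L_i\}\in K\big\}.$$
Filter this complex by the size of $\{i:\sigma_i\notin L_i\}$. The associated graded chain complex is
$$\bigoplus_{I\in K}\Big(\bigotimes_{i\in I}C(B_i)/C(L_i)\Big)\otimes\Big(\bigotimes_{i\notin I}C(L_i)\Big).$$

Suppose that $B_i\subseteq B_i'$ and that both are contractible, for every $i$. Then each map $C(B_i)/C(L_i)\to C(B_i')/C(L_i)$ is a homology isomorphism. By the Künneth formula and induction along the filtration, so is the inclusion $J(B_1,\dots,B_m)\subseteq J(B_1',\dots,B_m')$.

Let $\Sigma_i$ be the full simplex on $V_i$, and let $a_i$ be a new vertex. The choice $B_i=\Sigma_i$ gives $K(L_1,\dots,L_m)$. The choice $B_i=a_i*L_i$ gives $K*L_1*\dots*L_m$. Both choices are contained in $B_i'=a_i*\Sigma_i$. So the composition and the join have the same homology. ∎

**Lemma 3.2.** *If $L$ is not a simplex, then*
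$$\lambda_k(K\circ L)=\max_{I\subseteq[m]}\big(h_k(K[I])+|I|\,\lambda_k(L)\big).$$

*Proof.* Let $T=\bigsqcup T_i$ with $T_i\subseteq V_i$, and put $I=\{i:T_i\ne\varnothing\}$. By definition, $(K\circ L)[T]$ is the composition of $K[I]$ with the complexes $L[T_i]$ for $i\in I$. Lemma 3.1 gives
$$h_k\big((K\circ L)[T]\big)=h_k(K[I])+\sum_{i\in I}h_k(L[T_i]).$$
For fixed $I$, the nonempty sets $T_i$ can be chosen independently. Since $\lambda_k(L)\ge1$, the maximum defining $\lambda_k(L)$ is attained on a nonempty set. ∎

If $K$ is $k$-acyclic, the term $I=[m]$ drops out of this formula. The growth rate under iteration therefore depends on $k$.

**Proposition 3.3.** *Let $p$ be a prime, and let $K$ be a triangulation, with $m$ vertices, of the Moore space obtained by attaching a disc to a circle by the standard map of degree $p$. Put $K_1=K$ and $K_{r+1}=K\circ K_r$. Then*
$$\lambda_{\mathbb F_p}(K_r)=3\,\frac{m^r-1}{m-1},\qquad \lambda_k(K_r)\le 2\,\frac{(m-1)^r-1}{m-2}\quad\text{if }\operatorname{char}k\ne p.$$
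*If $p=2$ and $K$ is the six-vertex triangulation of $\mathbb{RP}^2$, the inequality is an equality.*

*Proof.* The complex $K$ is $2$-dimensional and $H_2(K;\mathbb F_p)\neq0$. So $h_{\mathbb F_p}(K[I])\le3$ for all $I$, with equality for $I=[m]$. By Lemma 3.2 and induction, no $K_r$ is a simplex, and
$$\lambda_{\mathbb F_p}(K_1)=3,\qquad\lambda_{\mathbb F_p}(K_{r+1})=m\,\lambda_{\mathbb F_p}(K_r)+3.$$

Now let $\operatorname{char}k\neq p$. Then $K$ is $k$-acyclic, so $h_k(K)=-\infty$. Being $2$-dimensional, $K$ has no nonzero $2$-cycles over $k$. Hence $h_k(K[I])\le2$ for all $I$, and
$$\lambda_k(K_1)\le2,\qquad\lambda_k(K_{r+1})\le(m-1)\,\lambda_k(K_r)+2.$$

In the six-vertex projective plane, any five vertices induce the complement of an open vertex star. This is a Möbius band, for which $h_k=2$. So both inequalities are equalities in that case. Solving the recursions gives the stated formulas. ∎

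## 4. From complexes to hyperbolic groups

This section proves Theorem D.

### 4.1. Input from simplicial nonpositive curvature

A simplicial complex is *flag* if every set of pairwise adjacent vertices is a face. It is *7-large* if it is flag and has no induced cycle of length $4$, $5$ or $6$. Induced subcomplexes and links of 7-large complexes are 7-large. A complex is *7-systolic* if it is connected and simply connected, and the links of its nonempty faces are 7-large.

We use two results of Januszkiewicz and Świątkowski.

**(I)** [JS1, Theorems 2.1 and 4.1] *A finite-dimensional 7-systolic complex is contractible, and its 1-skeleton is Gromov hyperbolic.*

It follows that a finite connected 7-large complex is aspherical, and that its fundamental group is torsion-free and hyperbolic.

**(II)** [JS1, §19] *For every $N\ge2$ and every prime $q$, there is a group acting on a 7-systolic complex with an $N$-simplex $\Sigma$ as strict fundamental domain, such that $\Sigma$ has trivial stabiliser, its codimension-one faces have stabilisers of order $q$, and all its nonempty faces have finite stabilisers.*

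A second construction proving (II) is given in [ABJLMS, §3].

### 4.2. The space

Let $L$ be a finite complex that is not a simplex. Let $V$ be its vertex set and put $N=|V|\ge2$. Choose a prime $q>N$, and let $D$ be the link of a vertex of $\Sigma$ in the complex given by (II). Identify the other $N$ vertices of $\Sigma$ with $V$. The quotient map to $\Sigma$ then colours the vertices of $D$ by $V$. The complex $D$ has the following properties.

- It is finite and 7-large.
- Each maximal face, called a *chamber*, has exactly one vertex of each colour.
- Each face with $N-1$ vertices lies in exactly $q$ chambers.

Let $\Omega$ be the set of chambers. For a face $s$ of $D$, let $\tau(s)\subseteq V$ be the set of colours that do **not** occur in $s$. Define
$$P=\{s\in D:\tau(s)\in L\},$$
ordered by inclusion, and let $X=X(L)$ be the order complex of $P$.

Since $V\notin L$, all members of $P$ are nonempty. Since $L$ is closed under taking subsets, any face of $D$ containing a member of $P$ also lies in $P$.

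**Proposition 4.1.** *Each component of $X$ is aspherical and has torsion-free hyperbolic fundamental group.*

*Proof.* Let $\Phi$ be the complex whose vertices are the nonempty faces of $D$, and in which a collection spans a face when its union is a face of $D$. Call $s,t\in D$ *joinable* if $s\cup t\in D$.

We first check that $\Phi$ is 7-large. This is a known property of face complexes, going back to Haglund; compare [JS2]. The complex $\Phi$ is flag because $D$ is.

Suppose that $\Phi$ has an induced cycle $s_0,\dots,s_{\ell-1}$ with $4\le\ell\le6$. Among all such cycles, choose one minimising $\sum|s_i|$. As $D$ is 7-large, some $s_i$ has at least two vertices, say $s_0$.

The faces $s_0$ and $s_2$ are not joinable. Since $D$ is flag, some vertex $x\in s_0$ is not joinable to $s_2$. On the other hand, $x$ is joinable to $s_1$ and to $s_{\ell-1}$. Let $j\ge3$ be least such that $x$ is joinable to $s_j$. Then:

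- $\{x\}\ne s_1$, because $s_1$ is joinable to $s_2$;
- $\{x\}\ne s_i$ for $2\le i<j$, because $x$ is not joinable to these faces;
- $\{x\}\ne s_j$, because $s_j$ is not joinable to $s_1$.

So $\{x\},s_1,\dots,s_j$ is an induced cycle of length between $4$ and $\ell$, with smaller total size. This contradiction shows that $\Phi$ is 7-large.

Hence the induced subcomplex $Y=\Phi[P]$ is 7-large. Let $\mathcal F$ be its poset of nonempty faces. Define order-preserving maps
$$f:\mathcal F\to P,\quad f(A)=\bigcup_{s\in A}s,\qquad\qquad g:P\to\mathcal F,\quad g(s)=\{t\in P:t\subseteq s\}.$$
We have $fg=\mathrm{id}$, and $A\subseteq gf(A)$ for all $A$. Comparable order-preserving maps are homotopic, so $X\simeq Y$. Now apply (I) to each component of $Y$. ∎

### 4.3. The upper bound: push-outs

Let $X_j\subseteq X$ be the order complex of $\{s\in P:|s|\le j\}$. Thus $X_0=\varnothing$ and $X_N=X$.

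Fix $s\in P$. A face of $s$ is determined by its colours. So $t\mapsto\tau(t)\smallsetminus\tau(s)$ is an order-reversing bijection from $\{t\in P:t\subsetneq s\}$ to the poset of nonempty faces of $\operatorname{lk}_L\tau(s)$. Writing $\operatorname{sd}$ for barycentric subdivision, we obtain push-outs
$$\begin{array}{ccc}
\displaystyle\bigsqcup_{s\in P,\ |s|=j}\operatorname{sd}\operatorname{lk}_L\tau(s)&\longrightarrow&X_{j-1}\\
\downarrow&&\downarrow\\
\displaystyle\bigsqcup_{s\in P,\ |s|=j}\operatorname{Cone}\big(\operatorname{sd}\operatorname{lk}_L\tau(s)\big)&\longrightarrow&X_j .
\end{array}\tag{2}$$
The cone on the empty space is a point.

**Proposition 4.2.** *If $G$ is the fundamental group of a component of $X$, then $\operatorname{cd}_kG\le\lambda_k(L)$ for every field $k$.*

*Proof.* Let $\mathcal M$ be a local system of $k$-vector spaces on $X$. On the cone indexed by $s$ it is constant, say with fibre $M_s$. By (2) and excision,
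$$H^i(X_j,X_{j-1};\mathcal M)\cong\bigoplus_{s\in P,\ |s|=j}\widetilde H^{i-1}(\operatorname{lk}_L\tau(s);k)\otimes_kM_s .$$
By Lemma 2.1, this vanishes for $i>\lambda_k(L)$. Induction on $j$ gives $H^i(X;\mathcal M)=0$ in the same range. The components of $X$ are aspherical, so $H^i(G;M)=0$ for every $kG$-module $M$ and every $i>\lambda_k(L)$. ∎

### 4.4. The lower bound: diagonals

**Proposition 4.3.** *If $n\ge1$ and $\widetilde H_{n-1}(L;k)\ne0$, then $H^n(X;k)\ne0$.*

*Proof.* For a chamber $c$ and a set $\sigma\subseteq V$, let $c-\sigma$ be the face of $c$ obtained by deleting the vertices with colours in $\sigma$. The last push-out (2) attaches one cone for each $c\in\Omega$, along the simplicial map
$$\varphi_c:\operatorname{sd}L\to X_{N-1},\qquad\varphi_c(\sigma)=c-\sigma .$$
It gives an exact sequence
$$H^{n-1}(X_{N-1};k)\xrightarrow{\ \rho\ }\bigoplus_{c\in\Omega}\widetilde H^{n-1}(L;k)\longrightarrow H^n(X;k),$$
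where $\rho=(\varphi_c^*)_{c\in\Omega}$. It suffices to show that $\rho$ is not onto.

Choose a reduced $(n-1)$-cycle $y$ in $\operatorname{sd}L$ with nonzero homology class. Evaluation on $y$ in each summand is a surjection
$$\operatorname{ev}:\bigoplus_{c\in\Omega}\widetilde H^{n-1}(L;k)\to k^\Omega.$$

For $v\in V$, let $\Delta_v\subseteq k^\Omega$ be the *partial diagonal* consisting of the functions whose value at $c$ depends only on $c-\{v\}$. Each face $c-\{v\}$ lies in exactly $q$ chambers, so $\dim\Delta_v=|\Omega|/q$.

Let $z$ be a simplicial $(n-1)$-cocycle on $X_{N-1}$. The function $\operatorname{ev}\rho[z]$ is a linear combination of functions
$$c\longmapsto z(\varphi_c(e)),$$
where $e=(\sigma_0\subsetneq\dots\subsetneq\sigma_{n-1})$ runs over the simplices occurring in $y$. For such an $e$, choose $v\in\sigma_0$. Every $\sigma_i$ contains $v$, so the oriented simplex $\varphi_c(e)$ depends only on $c-\{v\}$. The displayed function therefore lies in $\Delta_v$.

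Thus the image of $\operatorname{ev}\circ\rho$ lies in $\sum_v\Delta_v$. Since $q>N$,
$$\dim\sum_{v\in V}\Delta_v\le\frac{N}{q}\,|\Omega|<|\Omega| .$$
So $\operatorname{ev}\circ\rho$ is not onto, and neither is $\rho$. ∎

### 4.5. Proof of Theorem D

A finite free product of torsion-free hyperbolic groups is torsion-free and hyperbolic. Its cohomological dimension over any field is the maximum of those of its factors.

If $L$ is a simplex, take $G_L$ to be trivial. Otherwise, let $G_L$ be the free product of the fundamental groups of all components of all the spaces $X(L[T])$, where $T$ ranges over the subsets of $V$ that are not faces of $L$. This group is torsion-free and hyperbolic by Proposition 4.1.

Fix a field $k$ and put $n=\lambda_k(L)\ge1$. Since $\lambda_k(L[T])\le n$ for all $T$, Proposition 4.2 gives $\operatorname{cd}_kG_L\le n$.

Choose $T$ with $\widetilde H_{n-1}(L[T];k)\neq0$. Then $T$ is not a face of $L$. By Proposition 4.3, some component of $X(L[T])$ has nonzero $H^n(-;k)$. That component is aspherical, so the corresponding free factor has dimension at least $n$ over $k$. Hence $\operatorname{cd}_kG_L=n$. ∎

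## 5. Proofs of the main results

We pass from fields to the integers by a standard lemma. It applies to torsion-free hyperbolic groups and to their finite direct products.

**Lemma 5.1.** *If $G$ has a finite classifying space, then $\operatorname{cd}_{\mathbb Z}G=\max_k\operatorname{cd}_kG$, where $k$ runs over the prime fields.*

*Proof.* The inequality $\ge$ is clear. Put $n=\operatorname{cd}_{\mathbb Z}G$ and $M=H^n(G;\mathbb ZG)$. The trivial module $\mathbb Z$ has a resolution of length $n$ by finitely generated projective $\mathbb ZG$-modules. Hence $M$ is a finitely generated $\mathbb ZG$-module, and
$$H^n(G;A)\cong M\otimes_{\mathbb ZG}A$$
for every $\mathbb ZG$-module $A$; see [Br, VIII.6]. In particular $M\ne0$, so $M$ has a simple quotient. Each prime acts on a simple module either as zero or invertibly, so this quotient is a vector space over a prime field $k$. Therefore $H^n(G;kG)\cong M\otimes_{\mathbb Z}k\neq0$. ∎

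**Proof of Theorem A.** Apply Proposition 3.3 to the six-vertex projective plane, and let $G_r=G_{K_r}$ be the group from Theorem D. Then $\operatorname{cd}_{\mathbb F_2}G_r=3(6^r-1)/5$, while $\operatorname{cd}_kG_r=(5^r-1)/2$ whenever $\operatorname{char}k\ne2$. Lemma 5.1 gives the integral dimension. ∎

**Proof of Theorem B.** For each prime $p$, fix a complex $K$ as in Proposition 3.3. It has $m=m(p)\ge4$ vertices. Put
$$\alpha_p=\frac{\log m}{\log(m-1)},\qquad c_p=\frac{3^{1-\alpha_p}}{m},\qquad d_r=2\,\frac{(m-1)^r-1}{m-2}.$$
Since $d_1=2\le d$, there is a largest $r\ge1$ with $d_r\le d$. Then $d<d_{r+1}\le3(m-1)^r$, and so
$$\lambda_{\mathbb F_p}(K_r)\ \ge\ 3m^{r-1}\ =\ \frac3m\,(m-1)^{r\alpha_p}\ \ge\ \frac3m\Big(\frac d3\Big)^{\alpha_p}\ =\ c_p\,d^{\alpha_p}.$$
Also $\lambda_k(K_r)\le d$ whenever $\operatorname{char}k\neq p$.

For each $p\in S$, Lemma 2.2 now gives a complex $M_p$ with $\lambda_{\mathbb F_p}(M_p)=n_p$, and with $\lambda_k(M_p)\le d$ whenever $\operatorname{char}k\ne p$. Let $M_0$ be the boundary of a $d$-simplex, which has Leray number $d$ over every field. By Theorem D, the free product of $G_{M_0}$ and the groups $G_{M_p}$, for $p\in S$, has the required dimensions. ∎

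**Proof of Corollary C.** (1) For a nontrivial torsion-free hyperbolic group $G$, Bestvina and Mess [BM] prove that
$$\dim\partial G=\operatorname{cd}_{\mathbb Z}G-1,\qquad\dim_{\mathbb Q}\partial G=\operatorname{cd}_{\mathbb Q}G-1.$$
Apply this to the groups of Theorem A.

(2) Put $\beta=\max(1/\alpha_2,1/\alpha_3)<1$. Let $d\ge2$ be the least integer with $n\le c_2d^{\alpha_2}$ and $n\le c_3d^{\alpha_3}$. Then $d=O(n^\beta)$, so $d\le n$ for large $n$.

Apply Theorem B with $S=\{2\}$ and $n_2=n$ to obtain $G$, and with $S=\{3\}$ and $n_3=n$ to obtain $H$. Both groups have integral dimension $n$, by Lemma 5.1. Over each prime field $k$, at least one of them has dimension $d$. Therefore
$$\operatorname{cd}_k(G\times H)\le\operatorname{cd}_kG+\operatorname{cd}_kH\le n+d .$$
Lemma 5.1, applied to $G\times H$, gives $\operatorname{cd}_{\mathbb Z}(G\times H)\le n+d$. ∎

**Remark.** Theorem A shows that any bound $\operatorname{cd}_{\mathbb Z}G\le C(\operatorname{cd}_{\mathbb Q}G)^{\alpha}$ for torsion-free hyperbolic groups must have $\alpha\ge\log6/\log5\approx1.113$. It does not decide whether $\operatorname{cd}_{\mathbb Z}G$ is bounded by some function of $\operatorname{cd}_{\mathbb Q}G$.
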